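\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{tikz}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\B{\mathcal{B}}
\def\T{\mathbb{S}^1}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\renewenvironment{proof}{\noindent {\bf Proof.}}{ \hfill\qed\\ }
\newenvironment{proofof}[1]{\noindent {\bf Proof of #1.}}{ \hfill\qed\\ }

\title{Weak mixing and mixing in the random wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the billiard outside a Poisson process of rectangles with vertical and
horizontal sides (for example unit squares), at a fixed density. We show that the flow
seen from the particle is weakly mixing in every direction not parallel to the sides.
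If the sizes of the rectangles have a smooth spread, however small, then it is mixing in
every such direction, with absolutely continuous spectrum.
\end{abstract}
\maketitle

\section{Introduction}
A billiard table is called a VH-table when each of its walls is vertical or horizontal.
A particle in such a table uses only four velocities, so the billiard splits into one flow
for each direction $\theta$. For bounded tables these flows are well understood. They are
ergodic for almost every $\theta$ by the theorem of Kerckhoff, Masur and Smillie \cite{KMS},
and they are never mixing \cite{K}. Gutkin and Katok proved weak mixing in a given direction
for a generic table \cite{GK}, and M\'alaga Sabogal and Troubetzkoy proved it in almost every
direction for a generic table \cite{MST1}. Arana-Herrera, Chaika and Forni have since
determined all the tables which are weakly mixing in almost every direction \cite{ACF}.

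A much older question concerns a VH-table which is unbounded and random. In 1912 P.\ and
T.\ Ehrenfest let particles move among randomly placed parallel squares, and deduced from
Boltzmann's hypothesis of molecular chaos that the four velocities become equally frequent
\cite{EE}. Rigorous results on this \emph{wind-tree model} are of three kinds. Some treat
limits in which the density of the squares tends to zero \cite{G,LT}, some treat periodic
arrangements \cite{AH,DHL,FU}, and some treat arrangements which are generic in the sense of
Baire \cite{MST2}. For random squares at a fixed density the particle keeps returning to
obstacles it has already met, and when the squares may overlap this is predicted to make the
diffusion abnormally slow \cite{HC}. We know of no earlier proof that the velocities
equidistribute in a Poisson table of fixed density, even in time average.

In this article we prove the Ehrenfests' conclusion for Poisson tables. We show that the flow
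seen from the particle is weakly mixing in \emph{every} direction, including their direction
$\pi/4$, and that it is mixing if the obstacles have slightly random sizes. Neither statement
holds for a bounded table. We also treat all stationary random VH-tables, in almost every
direction.

The proof has three ingredients. The first is a theorem on invariant functions in almost every
direction which needs no compactness. Its method is not ours: we adapt the analytic approach by
which irrational triangles were recently shown to be ergodic and weakly mixing \cite{O1,O2}.
The underlying identity for angular Fourier coefficients goes back to Guillemin and Kazhdan
\cite{GuK}, and on translation surfaces to Forni \cite{F}. We give a full proof of the form
that we need. The second ingredient replaces almost every direction by every direction. A Poisson
table contains dead-end slots, and changing their depths acts on the dynamics like a change of
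direction while preserving the law of the table. The third gives mixing. An orbit of length $t$
cannot detect a dilation of the table by a factor $1+O(1/t)$, yet such a dilation shifts its clock
by an amount of order one. This is close in spirit to Keplerian shear \cite{T}.

\section{Definitions and main results}
We refer to \cite{MT} for polygonal billiards and to \cite{LP} for Poisson processes.
Here a \emph{VH-table} is a closed set $\B\subset\R^2$ with connected interior which, near each
boundary point, is a half-plane, a quadrant or the complement of a quadrant, bounded by vertical
and horizontal lines. Corners of the last kind are called \emph{tips}. We assume that there is at
least one corner.

Fix $\theta\in(0,\pi/2)$. The velocity of the particle is $(\sigma_1\cos\theta,\sigma_2\sin\theta)$
with $\sigma\in\{\pm1\}^2$. A vertical wall changes $\sigma_1$, a horizontal wall changes
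$\sigma_2$, a corner of angle $\pi/2$ changes both, and an orbit stops at a tip. Glue the four copies
$\B\times\{\sigma\}$ along the walls and remove the tips. With the coordinates
$(\sigma_1x,\sigma_2y)$ this is a connected translation surface, the \emph{unfolding} of $\B$, on
which the billiard is the straight line flow in the direction $\theta$.

A \emph{random VH-table} is given by a standard probability space $(\Omega,\P)$, an ergodic measure
preserving action $\omega\mapsto\omega-x$ of $\R^2$, and a measurable family of VH-tables with
$\B(\omega-x)=\B(\omega)-x$. We require that the mean number of tips in the unit square be finite.
The \emph{phase space} is
$$M=\{(\omega,\sigma):0\in\B(\omega)\},$$
with the probability $\mu$ proportional to $\P$ times counting measure. If the particle starts from
the origin in the state $\sigma$, and at time $t$ is at $x(t)$ in the state $\sigma(t)$, we put
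$$\phi^\theta_t(\omega,\sigma)=(\omega-x(t),\sigma(t)).$$
This is the \emph{flow seen from the particle} (compare \cite{L}). It preserves $\mu$. It is
\emph{weakly mixing} if it is ergodic and has no nonconstant eigenfunction, and \emph{mixing} if
$\int F\cdot G\circ\phi_t^\theta\,d\mu\to\int F\,d\mu\int G\,d\mu$ for all $F,G\in L^2(\mu)$.

In a \emph{Poisson wind-tree} $\omega$ is a collection of closed rectangles with vertical and
horizontal sides, which may overlap. Their centers form a Poisson process of intensity $\beta>0$.
Their side lengths $(a,b)$ are independent of the centers and of each other, with a common law
$\kappa$ on $(0,d]^2$ for some $d$. We assume that almost surely the complement of the rectangles has
exactly one unbounded component, and $\B(\omega)$ is the closure of that component. The assumption
holds for all small $\beta$, since the diameters of the clusters of rectangles then have exponential
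tails (see \cite{MR}). The overlapping Ehrenfest model is the case $\kappa=\delta_{(1,1)}$,
$\theta=\pi/4$.

\begin{theorem}\label{every}
For every Poisson wind-tree and every $\theta\in(0,\pi/2)$ the flow $\phi^\theta_t$ is weakly mixing.
\end{theorem}

We say that the \emph{sizes have density} $q$ if $\kappa$ is the law of $e^{S}(a',b')$, where
$(a',b')$ is bounded and $S$ is independent of $(a',b')$ with a compactly supported density $q$.
For example the rectangles may be squares whose sides lie as close to $1$ as we like.

\begin{theorem}\label{mixing}
Consider a Poisson wind-tree whose sizes have a density $q$ with
\begin{equation}\label{hell}
\int\big(\sqrt{q(s+\e)}-\sqrt{q(s)}\big)^2ds=o(|\e|)\quad\text{as }\e\to0.
\end{equation}
Then $\phi^\theta_t$ is mixing for every $\theta\in(0,\pi/2)$. If $\sqrt q$ is of class $C^2$, then
the spectrum of $\phi_t^\theta$ on the functions of mean zero is absolutely continuous.
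\end{theorem}

By Theorem \ref{every}, almost surely the particle has each of the four velocities a quarter of the
time, and $x(t)/t\to0$. If it starts with a prescribed velocity, then the law of its velocity at time
$t$ tends to the uniform law as $t\to\infty$ along a set of density one. Under the hypothesis of
Theorem \ref{mixing} no times have to be excluded. By the ergodic theorem for translations, this law
is also what one sees in almost every single table, for a cloud of particles spread uniformly over a
large disc.

The last theorem covers, for instance, every ergodic process of disjoint squares. Call a random
VH-table \emph{arithmetic} if almost surely the abscissas of its vertical walls lie in an arithmetic
progression, or almost surely the ordinates of its horizontal walls do.

\begin{theorem}\label{almost}
For every random VH-table the flow $\phi^\theta_t$ is ergodic for almost every $\theta$. It is weakly
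mixing for almost every $\theta$ if the table is not arithmetic, and for no $\theta$ if it is.
\end{theorem}

\section{Proof of weak mixing in almost every direction}\label{ae}
We will apply one argument to three different spaces, so we isolate what it uses. A \emph{flat system}
is a standard finite measure space $(Z,m)$ with a measurable function $r:Z\to(0,1]$ and a measurable
map $(w,z)\mapsto\tau_wz\in Z$, defined for $w\in\R^2$ with $|w|<r(z)$, such that
\begin{enumerate}
\item[(F1)] $\tau_0z=z$, $|r(\tau_wz)-r(z)|\le|w|$, and $\tau_{w'}\tau_wz=\tau_{w+w'}z$ if
$|w|+|w'|<r(z)$;
\item[(F2)] $\tau_w$ is injective and measure preserving on $\{r>2|w|\}$;
\item[(F3)] $m\{r\le\e\}\le C\e^2$ for all $\e>0$.
\end{enumerate}
In our examples $\tau_w$ is translation by $w$ on a surface and $r$ is the distance to the
singularities, cut off at a constant.

Composing small translations in the direction $\alpha\in\T$ defines a flow $\phi^\alpha_t$. For
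$0<\e<1\le L$ we have
\begin{equation}\label{tube}
m\big\{z:\ \phi^\alpha_tz\text{ is undefined or }r(\phi^\alpha_tz)\le\e\text{ for some }|t|\le L\big\}
\le C'\e L.
\end{equation}
Indeed, for such a point $r(\phi^\alpha_{n\e}z)\le3\e$ for some $|n|\le L/\e$. By (F2) and (F3), the
points for which this first happens at a given $n$ have measure at most $9C\e^2$. In particular the
flow is defined almost everywhere, and it preserves $m$.

We call a function $u$ \emph{locally constant} if, for almost every $w$, we have $u\circ\tau_w=u$
almost everywhere on $\{r>3|w|\}$.

\begin{proposition}\label{key}
In a flat system, for almost every $\alpha$, every $\phi^\alpha_t$-invariant function in $L^2(Z)$ is
locally constant.
\end{proposition}

\begin{proof}
Let $|F|\le1$ and let $u(z,\alpha)$ be the limit of the Birkhoff averages of $F$ in the direction
$\alpha$. The space $L^2(Z)$ is separable and the locally constant functions form a closed subspace.
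So it is enough to show that $u(\cdot,\alpha)$ is locally constant for almost every $\alpha$. We write
$\phi_t(z,\alpha)=(\phi^\alpha_tz,\alpha)$ and give $\T$ total mass one. All norms are $L^2$ norms.

A \emph{test function} on $Z$, or on $Z\times\T$, is a bounded measurable function $v$ which vanishes
on $\{r\le\delta\}$ for some $\delta>0$, and for which $w\mapsto v(\tau_wz)$ is smooth with uniformly
bounded derivatives of each order. Its derivatives at $w=0$ are denoted by
$\nabla v=(\partial_1v,\partial_2v)$. By (F2) we can integrate test functions by parts.

Fix a smooth probability density $K$ supported in the open unit disc. If $f$ is bounded and vanishes on
$\{r\le5\e\}$, put
$$K_\e f(z)=\int K(w)f(\tau_{\e w}z)\,dw,$$
with $K_\e f=0$ on $\{r\le\e\}$. This is a test function. We have
$|\nabla K_\e f|\le C\e^{-1}\sup|f|$ and $\|K_\e f\|\le\|f\|$. By Lebesgue's differentiation theorem and
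(F2), $K_\e(f1_{r>5\e})\to f$ in $L^2$ for every bounded $f$. Thus test functions are dense.

\smallskip
\emph{The energy identity.} Let $\partial=(\partial_1-i\partial_2)/2$ and
$\bar\partial=(\partial_1+i\partial_2)/2$. The derivatives along and across the flow are
$$X=e^{i\alpha}\partial+e^{-i\alpha}\bar\partial,\qquad Y=i(e^{i\alpha}\partial-e^{-i\alpha}\bar\partial).$$
Writing $v=\sum v_ne^{in\alpha}$ we get
$$(Xv)_n=\partial v_{n-1}+\bar\partial v_{n+1},\qquad (Yv)_n=i(\partial v_{n-1}-\bar\partial v_{n+1}).$$
For test functions $f,f'$ on $Z$, integration by parts gives
$\inner{\partial f}{\partial f'}=\inner{\bar\partial f}{\bar\partial f'}=\frac14\inner{\nabla f}{\nabla f'}$.
Hence for test functions $v,v'$ on $Z\times\T$
\begin{multline*}
2i\big(\inner{(Xv)_n}{(Yv')_n}-\inner{(Yv)_n}{(Xv')_n}\big)\\
=\inner{\nabla v_{n-1}}{\nabla v'_{n-1}}-\inner{\nabla v_{n+1}}{\nabla v'_{n+1}}.
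\end{multline*}
Fix $j\in\Z$ and let $\Pi$ be the orthogonal projection onto the modes $n=j+1,j+3,\dots$. It commutes with
$\nabla$. Summing over these $n$ and integrating by parts, we obtain
\begin{equation}\label{energy}
\begin{split}
\inner{\nabla v_j}{\nabla v'_j}&=2i\big(\inner{\Pi Xv}{Yv'}-\inner{\Pi Yv}{Xv'}\big)\\
&=-2i\big(\inner{Y\Pi Xv}{v'}+\inner{\Pi Yv}{Xv'}\big).
\end{split}
\end{equation}

\emph{Smoothing.} Fix $c\in(0,1)$. For $\e<c/5$ let $L=c/\e$, and let $G$ be the set of $(z,\alpha)$ whose
orbit is defined and stays in $\{r>5\e\}$ for $|t|\le L$. By \eqref{tube} its complement has measure at most
$Cc$. Put
$$f=\frac1L\int_0^L(1_Gu)\circ\phi_t\,dt,\qquad \dot f=\frac1L\big((1_Gu)\circ\phi_L-1_Gu\big).$$
Both functions vanish on $\{r\le5\e\}$. The function $\dot f$ is the derivative of $f$ along the flow, and
$|\dot f|\le2\e/c$. Since $u$ is invariant, $\|f-u\|\le C\sqrt c$. Let $v^\e=K_\e f$. By (F1),
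$Xv^\e=K_\e\dot f$. Therefore
\begin{equation}\label{bounds}
\|\nabla v^\e\|\le\frac C\e,\qquad\|Xv^\e\|\le\frac{C\e}c,\qquad\|\nabla Xv^\e\|\le\frac Cc,
\end{equation}
and $\limsup_{\e\to0}\|v^\e-u\|\le C\sqrt c$, with $C$ independent of $c$ and $\e$.

\smallskip
\emph{The limit.} The first line of \eqref{energy} and \eqref{bounds} give $\|\nabla v^\e_j\|^2\le C/c$.
Choose a sequence $\e\to0$ along which $v^\e\to u^c$ and $\nabla v^\e_j\to g$ weakly. Then
$\|u^c-u\|\le C\sqrt c$. Put $v=v^\e$ and $v'=v^{\e'}$ in \eqref{energy} and let $\e'\to0$. As
$\|Xv^{\e'}\|\to0$, we get
$$\inner{\nabla v^\e_j}{g}=-2i\inner{Y\Pi Xv^\e}{u^c}.$$
Now let $\e\to0$. The left side tends to $\|g\|^2$. The functions $Y\Pi Xv^\e$ are bounded in $L^2$ by
\eqref{bounds}, and for every test function $\psi$
$$\inner{Y\Pi Xv^\e}{\psi}=-\inner{\Pi Xv^\e}{Y\psi}\to0.$$
So they tend weakly to zero, and $g=0$.

This says that $\int u^c_j\,\nabla\psi\,dm=0$ for all test functions $\psi$ on $Z$. Letting $c\to0$ we get
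the same for $u_j$. If $\psi$ vanishes on $\{r\le3|w|\}$, it follows that $\int u_j\cdot\psi\circ\tau_{sw}\,dm$
does not depend on $s\in[0,1]$. Hence $u_j\circ\tau_{-w}=u_j$ almost everywhere on $\{r>3|w|\}$. This holds
for all $j$ and $w$, and Fubini's theorem finishes the proof.
\end{proof}

\begin{proofof}{Theorem \ref{almost}}
The phase space $M$ is a flat system: $\tau_w$ moves the particle by $w$ in the unfolding, and $r$ is its
distance to the tips, cut off at $1$. Property (F2) follows from stationarity, and (F3) from the finite
intensity of the tips.

Let $f$ be locally constant. By stationarity and Fubini's theorem, for almost every $\omega$ the function
$(x,\sigma)\mapsto f(\omega-x,\sigma)$ is almost everywhere constant near each point of the unfolding. The
unfolding is connected, so this function is almost everywhere constant. Its value is a translation invariant
function of $\omega$, hence $f$ is constant. By Proposition \ref{key} the flow is ergodic for almost every
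$\theta$.

For weak mixing we pass to the product, as in \cite{CF}. The space $M\times M$ is a flat system for the
diagonal translations and the function $\min(r(z),r(z'))$. Take $\theta$ for which Proposition \ref{key} holds
in both systems, and let $f\circ\phi^\theta_t=e^{i\lambda t}f$ with $|f|=1$ and $\lambda\ne0$. Then
$f(z)\overline{f(z')}$ is invariant, and so locally constant. Thus $f(\tau_wz)=\chi(w)f(z)$ for almost all
$(z,w)$ with $w$ small and $3|w|<r(z)$, where $\chi$ does not depend on $z$. By (F1) the function $\chi$ is
multiplicative almost everywhere near $0$, so $\chi(w)=e^{i\xi\cdot w}$. Here $\xi\neq0$ because
$\lambda\ne0$. Hence on almost every unfolding $f$ is locally a multiple of $e^{i\xi\cdot w}$, and on the copy
$\B(\omega)\times\{\sigma\}$ it has the form
$$c_\sigma(\omega)\exp i(\sigma_1\xi_1x+\sigma_2\xi_2y).$$
Suppose that $\xi_1\ne0$; the other case is symmetric. Continuity across a vertical wall with abscissa $x_0$
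gives $e^{2i\xi_1x_0}=c_{(-,+)}/c_{(+,+)}$. The right side does not depend on the wall, so the table is
arithmetic.

Conversely, suppose that the abscissas lie in a progression. By ergodicity their differences generate a
non-random group $\ell\Z$, and $\ell\neq0$ by stationarity. If $x_0(\omega)$ is any of them, then
$\exp(-2\pi i\sigma_1x_0/\ell)$ is an eigenfunction with eigenvalue $2\pi\cos\theta/\ell$.
\end{proofof}

\section{Proof of weak mixing in every direction}
Fix a Poisson wind-tree and $\theta\in(0,\pi/2)$, and put $k=\tan\theta$. A diagonal linear map changes only
$\beta$, $\kappa$, $\theta$ and the speed. So we may assume that $(1,1)$ is in the support of $\kappa$.

We use the Mecke formula \cite[Chapter 4]{LP}: the expectation of a sum over $n$-tuples of distinct rectangles
of $\omega$ is obtained by adding $n$ rectangles to $\omega$ and integrating against the intensity. One
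consequence is the following. Given countably many nontrivial affine relations between the centers of finitely
many rectangles, whose constant terms may depend on the side lengths, almost surely no tuple satisfies any of
them.

\begin{lemma}\label{keane}
Almost surely no orbit is periodic or goes from a tip to a tip, and every half-orbit in $\B(\omega)$ which does
not stop at a tip is unbounded.
\end{lemma}

\begin{proof}
Consider a periodic orbit, or an orbit between tips. The horizontal and vertical distances that it travels
satisfy $L_v=kL_h>0$. Let the rectangles it touches have centers $(x_i,y_i)$ and sides $(a_i,b_i)$. A
reflection in a vertical side of the $i$th rectangle contributes $\pm2x_i-a_i$ to $L_h$. An endpoint on this
rectangle contributes $\pm x_i+a_i/2$ if the adjacent piece of orbit runs directly above or below the
rectangle, and $\pm x_i-a_i/2$ otherwise. The same holds for $L_v$ with the coordinates exchanged.

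It suffices to show that some $x_i$ or $y_i$ has a nonzero total coefficient. Suppose not. A periodic orbit
would then have $L_h\le0$. For an orbit between tips, parity forces both tips to belong to one rectangle. Since
$L_h>0$, the orbit runs directly above or below this rectangle at both ends. So it runs directly beside it at
neither end, and $L_v<0$. This contradiction proves the first claim.

Suppose that a half-orbit is bounded and meets no tip. Cut $\B(\omega)$ off by a much larger square and unfold
the piece containing the orbit to a compact translation surface. On such a surface the closure of a
non-periodic half-orbit which meets no singularity is a subsurface bounded by saddle connections parallel to the
flow \cite[\S11]{S}. This subsurface stays away from the sides of the square. So its boundary is nonempty and
consists of orbits between tips of $\B(\omega)$, which we have excluded.
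\end{proof}

Next we describe the dead-end slots. A \emph{tile} is a rectangle with both sides in $(0.99,1.01)$. Fix $h_0>0$
with $h_0<\min(1,k)/40$. Five tiles of $\omega$ form a \emph{pocket} if, after a translation and possibly a
reflection in a vertical line, they are placed as follows (Figure \ref{fig}).
\begin{itemize}
\item The \emph{ceiling} has its lower left corner at $(0,0)$.
\item The \emph{floor} has its upper left corner at $(x_0,-h)$, where $h_0<h<2h_0$ and $|x_0|<h_0/(10\max(1,k))$.
\item Two back tiles have their lower left corners within $0.01$ of $(0.7,-0.1)$ and $(0.7,-0.9)$.
\item The left side of the \emph{piston} has its midpoint at $(p,y_0)$, where $|y_0|<0.01$ and
$0.3\le p<0.3+2h/k$.
\item No other rectangle meets $[-3,3]^2$.
\end{itemize}
The segment $\{0.2\}\times[-h,0]$ is the \emph{mouth} of the pocket.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=2.2]
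\fill[gray!25] (0,0) rectangle (1,1);
\fill[gray!25] (0,-1.1) rectangle (1,-0.1);
\fill[gray!25] (0.7,-0.9) rectangle (1.7,0.9);
\fill[gray!25] (0.38,-0.5) rectangle (1.38,0.5);
\draw (0,0) rectangle (1,1);
\draw (0,-1.1) rectangle (1,-0.1);
\draw (0.7,-0.12) rectangle (1.7,0.88);
\draw (0.7,-0.88) rectangle (1.7,0.12);
\draw[dashed,thick] (0.38,-0.5) rectangle (1.38,0.5);
\draw[very thick] (0.2,-0.1) -- (0.2,0);
\draw[->] (-0.4,-0.05) node[left]{\footnotesize mouth} -- (0.17,-0.05);
\end{tikzpicture}
\caption{A pocket. The piston is dashed.}\label{fig}
\end{figure}

Outside the slot between floor and ceiling, the piston is covered by the other four tiles for every allowed
value of $p$. So changing $p$ changes the table only through the depth of the slot. A pocket is a whole cluster
of rectangles, and the cluster determines the role of each tile. A square of side $6$ which meets the end of the
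slot also meets the floor or the ceiling. Thus moving a piston within its range neither creates nor destroys a
pocket. In a bounded window the Poisson law has constant density with respect to the centers. It follows that,
given all the other data, \emph{the positions $p$ of the pistons are independent and uniformly distributed in
their ranges}.

\begin{lemma}\label{hit}
Almost surely every half-orbit in $\B(\omega)$ stops at a tip or crosses a mouth.
\end{lemma}

\begin{proof}
Distances are taken in the maximum norm. We first show that for a given starting point and velocity
\begin{equation}\label{exp}
\P\{\text{the orbit reaches distance }n\text{ without crossing a mouth}\}\le Ce^{-cn}.
\end{equation}
The same bound will hold if we add to $\omega$ a rectangle with a corner at the starting point.

Start at the origin and let $\ell=d+10$. Call a rectangle \emph{old} if its left side has abscissa at most
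$j\ell$, and \emph{new} otherwise. Condition on the old rectangles. They determine the orbit until it first
reaches the line $x=j\ell$; suppose that it does. Continue it as if there were no new rectangles. No old
rectangle can turn it back, since that would take a left side beyond the line. Hence, after a path of bounded
length, it stops at a tip or reaches a point $z$ with abscissa $j\ell+d+5$. In the second case the last part of
the path is straight, and no old rectangle meets the square of side $8$ centered at $z$.

With conditional probability at least some $c_0>0$ the following happens. In the first case, no new rectangle
meets the path. In the second case, the new rectangles meeting the path or the square are exactly five tiles, and
they form a pocket near $z$, opening towards the particle, whose slot the straight path enters within $h_0/5$ of
its middle height. On this event the true orbit stops or crosses a mouth before it reaches $x=(j+1)\ell$. The
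event depends only on rectangles whose left side has abscissa at most $(j+1)\ell$. So the probability of reaching
$x=n$ without crossing a mouth decays exponentially.

The same argument applies to the lines $x=-n$ and $y=\pm n$; in each case we open the pocket against the
horizontal velocity of the particle. This proves \eqref{exp}. By the Mecke formula and the Borel--Cantelli lemma,
almost surely:
\begin{enumerate}
\item[(i)] no orbit from a rational point is unbounded and avoids all mouths;
\item[(ii)] for all large $n$, no orbit from a tip within distance $5n$ of the origin travels distance $n$ without
crossing a mouth.
\end{enumerate}

Suppose that a half-orbit $\gamma$ meets no tip and no mouth. It is unbounded by Lemma \ref{keane}. Let $\gamma_n$
be its initial arc up to distance $4n$ from the origin. In the unfolding, slide $\gamma_n$ vertically by up to
$1$, stopping if it meets a tip. Each mouth unfolds to closed vertical geodesics. So if a slid arc crossed a mouth,
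then $\gamma_n$ would too. If the sliding stops at a tip, then the last arc contains only one tip by Lemma
\ref{keane}, and one of its two halves contradicts (ii) when $n$ is large. Hence no tip is ever met. The slid
copies of $\gamma$ then fill an open set of unbounded orbits which avoid all mouths, contradicting (i).
\end{proof}

Let $\Sigma$ be the set of $(\omega,\sigma)\in M$ for which the origin lies on a mouth and the particle is leaving
the pocket. By Lemma \ref{hit} this is a cross-section of the flow. Let $T$ be the first return map, $\rho$ the
return time and $\nu$ the flux measure. The return time is bounded below, so $\nu$ is finite, and $T$ preserves it.

For a pocket of height $h$, the outgoing points form a closed vertical geodesic of length $2h$ in the unfolding. We
call it the \emph{circle} of the pocket and use the unfolded ordinate $\eta\in\R/2h\Z$ as its coordinate. The measure
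$\nu$ is uniform along each circle. Let $R_s:\Sigma\to\Sigma$ add $s$ to $\eta$.

By Lemma \ref{hit}, $T$ is defined at every point of a circle except those whose orbit reaches a tip first. Away from
these \emph{cut points} it is locally a translation in $\eta$. Each tip has three incoming orbits, so it produces at
most three cut points. By stationarity, the mean number of cut points per unit area is therefore finite. By time
reversal the same holds for $T^{-1}$.

An orbit which enters a pocket with ordinate $\eta$ leaves it with ordinate
$$\eta+2k(p-0.2)\pmod{2h},$$
after a time $2(p-0.2)/\cos\theta$. The range of $p$ consists of two intervals of length $h/k$. We define two
transformations of $\Omega$.
\begin{itemize}
\item $\Theta_s$ adds $s/(2k)$ to the position of every piston, cyclically within the interval containing it.
\item $\Xi$ moves every piston by $\pm h/k$ into the other interval.
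\end{itemize}
They preserve $\P$, commute with translations and do not move the mouths. So they act on $\Sigma$, preserve $\nu$ and
commute with the maps $R_s$. From the formula above,
\begin{equation}\label{twist}
T\,\Theta_s=\Theta_s\,R_s\,T,\qquad T\,\Xi=\Xi\,T.
\end{equation}
Thus $T$ is isomorphic to $R_sT$ for every $s$. The parameter $s$ will play the role of the direction.

\begin{lemma}\label{circle}
Let $A:\Sigma\to\{\zeta\in\mathbb C:|\zeta|=1\}$ be measurable, constant on each circle and invariant under all
$\Theta_s$. If $g\in L^\infty(\nu)$ satisfies $g\circ T=(A\circ T)\,g$, then $g$ is almost everywhere constant on
almost every circle.
\end{lemma}

\begin{proof}
Let $Z$ be the space of triples $(y,\zeta,t)$ with $y\in\Sigma$, $|\zeta|=1$ and $0\le t\le1$, with the product measure
and the identification
$$(y,\zeta,1)\sim\big(Ty,\ \zeta\,\overline{A(Ty)},\ 0\big).$$
For fixed $\zeta$ each circle gives a flat cylinder of height $1$ with coordinates $(\eta,t)$. The tops and bottoms of
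these cylinders are divided into finitely many arcs by the cut points of $T$ and $T^{-1}$, and the arcs are glued by
translations. Let $\tau_w$ be translation on the resulting surfaces, and let $r$ be the distance to the cut points, cut
off at $1/2$.

Property (F1) is clear. Property (F2) holds because $R_s$ and $T$ preserve $\nu$. A point with $r\le\e<1/2$ is within
$\e$ of a cut point on the boundary of its own cylinder. As the cut points have finite intensity, (F3) follows. So $Z$
is a flat system.

By Proposition \ref{key} there is an $s\in\R$ such that every function invariant under the flow in the direction $(s,1)$
is locally constant. Let $g_s=g\circ\Theta_s$. By \eqref{twist},
$$g_s(R_sTy)=A(Ty)\,g_s(y).$$
Consider $u(y,\zeta,t)=\zeta\,g_s(R_{s(1-t)}y)$. It is constant along lines of direction $(s,1)$ in each cylinder, and the
last equation says that it respects the identification. So $u$ is invariant, and hence locally constant. Therefore $g_s$ is
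constant on circles, and so is $g=g_s\circ\Theta_{-s}$.
\end{proof}

\begin{proofof}{Theorem \ref{every}}
Let $f$ be a bounded invariant function on $M$. It is given by a $T$-invariant function on $\Sigma$, which is constant on
circles by Lemma \ref{circle} with $A=1$. Fix a typical $\omega$ and any point of the unfolding. By Lemma \ref{keane} its
forward or its backward orbit meets no tip, and by Lemma \ref{hit} this half-orbit crosses a circle. The orbits of all
nearby points cross the same circle. So $f$ is almost everywhere constant near each point of the unfolding. As in the proof
of Theorem \ref{almost}, $f$ is constant. Thus the flow is ergodic.

Suppose now that it has an eigenvalue $\lambda\ne0$. We then have a function $f$ on $\Sigma$ with $|f|=1$ and
$f\circ T=e^{i\lambda\rho}f$. For a pocket of height $h$ let $\chi=1$ if $\Xi$ makes it deeper and $\chi=-1$ otherwise. The
map $\Xi$ adds $2\chi h/\sin\theta$ to the time spent in this pocket, and changes nothing else along the orbit. Hence by
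\eqref{twist} the function $g=(f\circ\Xi)\,\bar f$ satisfies
$$g\circ T=(A\circ T)\,g,\qquad A=\exp(2i\lambda\chi h/\sin\theta).$$
The function $A$ is constant on circles and invariant under $\Theta_s$. By Lemma \ref{circle}, $g$ has a constant value $g_i$
on the circle of each pocket $i$, and $|g_i|=1$.

Choose pockets $i$ and $j$, possibly equal, such that $T$ maps an arc of the circle of $i$ into the circle of $j$. Then
$g_j=A_jg_i$. The reversed orbits leave $j$ and enter $i$, so also $g_i=A_ig_j$. Thus $A_iA_j=1$, that is
$$\chi_ih_i+\chi_jh_j\in\frac{\pi\sin\theta}{\lambda}\,\Z.$$
Whether or not $i=j$, this is a nontrivial affine relation between the ordinates of the centers of the floors and ceilings.
Almost surely no such relation holds, and we have a contradiction.
\end{proofof}

\section{Proof of mixing}
\begin{proofof}{Theorem \ref{mixing}}
Membership of $\B(\omega)$ is not a local property. We therefore work on the larger space $\hat M$ of all $(\omega,\sigma)$ for
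which no rectangle covers the origin, and extend functions on $\hat M$ by zero. The flow $\phi_t=\phi_t^\theta$ acts on $\hat M$,
and $M$ is an invariant subset. Let $\E$ denote expectation over $\omega$ and a uniform $\sigma$.

Let $D_\e$ be the dilation of configurations by the factor $e^\e$, and let $\P_\e$ be the law of $D_{-\e}\omega$. If we label a
rectangle by its center and by $(a',b',S)$, then $\P_\e$ is again a Poisson law, with $\beta q(S)$ replaced by $g_\e(S)^2$, where
$$g_\e(S)=\sqrt\beta\,e^{\e}\sqrt{q(S+\e)}.$$

We use observables of the form $F=\int\psi(\e)\,F_0\circ D_\e\,d\e$. Here $\psi$ is smooth and supported in $(-1,1)$, and $F_0$ is
a bounded continuous function on $\hat M$ which depends only on $\sigma$ and on the rectangles centered in a bounded set. Such
observables are dense in $L^2(\hat M)$. Fix two of them, $F$ and $G$, and let $C(t)=\E[F\cdot\bar G\circ\phi_t]$. Since
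$\phi_{e^\e t}\circ D_\e=D_\e\circ\phi_t$, we have
\begin{equation}\label{dil}
C(e^\e t)=\E_\e[\Phi_\e],\qquad\Phi_\e=(F\circ D_\e)\cdot(\bar G\circ D_\e\circ\phi_t).
\end{equation}
For $|\e|\le1$ the function $\Phi_\e$ and its first two derivatives in $\e$ are bounded, uniformly in $t$.

Let $t\ge1$ and cut the plane into unit cells. To compute $\Phi_\e$ we follow the orbit up to time $t$ and uncover, one at a time,
the rectangles centered in each cell that comes within a fixed distance of it. This procedure does not depend on $\e$. It uncovers at
most $N=O(t)$ cells, and we uncover further cells so as to have exactly $N$. Each cell is chosen on the basis of $\sigma$ and of the
cells already seen. Hence under $\P_\e$ the contents of the $N$ cells, translated to the origin, are independent and each has the law
of one cell.

Let $\Psi_\e^2$, with $\Psi_\e\geq0$, be the density of their joint law with respect to a fixed Poisson law which dominates all of
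them. Summing over the number of points in a cell gives the usual formula
\begin{equation}\label{aff}
\inner{\Psi_\e}{\Psi_{\e'}}=\exp\big(-\tfrac N2\|g_\e-g_{\e'}\|^2\big).
\end{equation}
In particular $\|\Psi_\e-\Psi_0\|^2\le N\|g_\e-g_0\|^2$. Formula \eqref{dil} now reads $C(e^\e t)=\int\Psi_\e^2\Phi_\e$, and so by
the Cauchy--Schwarz inequality
\begin{equation}\label{slow}
|C(e^\e t)-C(t)|=O\big(|\e|+\sqrt t\,\|g_\e-g_0\|\big).
\end{equation}

By \eqref{hell} we have $\|g_\e-g_0\|^2=o(|\e|)$. Taking $e^\e=1+b/t$, we find that $C(t+b)-C(t)\to0$ as $t\to\infty$, for each fixed
$b$. By density the same is true for all $F,G\in L^2(\hat M)$, and in particular for functions supported on $M$. Let
$U_tG=G\circ\phi_t$ on $L^2(M)$. We have shown that every weak limit of $U_tG$ as $t\to\infty$ is invariant under all $U_b$. By
Theorem \ref{every} this limit is a constant, which must be $\int G\,d\mu$. Thus the flow is mixing.

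Suppose now that $\sqrt q$ is $C^2$. Then $\|g_\e-g_0\|=O(\e)$ and $\|g_\e-2g_0+g_{-\e}\|=O(\e^2)$. Fix $b>0$ and take $\e=b/t$. By
\eqref{aff},
$$\|\Psi_{\e_1}-\Psi_{\e_2}\|^2=N\|g_{\e_1}-g_{\e_2}\|^2+O(t^{-2})\qquad(\e_1,\e_2\in\{0,\pm\e\}).$$
The parallelogram law, applied to the $\Psi$'s and to the $g$'s, then gives
$$\|\Psi_\e-2\Psi_0+\Psi_{-\e}\|^2=N\|g_\e-2g_0+g_{-\e}\|^2+O(t^{-2})=O(t^{-2}).$$
Therefore
$$\Psi_\e^2-2\Psi_0^2+\Psi_{-\e}^2=2\Psi_0(\Psi_\e-2\Psi_0+\Psi_{-\e})+(\Psi_\e-\Psi_0)^2+(\Psi_{-\e}-\Psi_0)^2$$
has $L^1$ norm $O(1/t)$. Since $\Phi_{\pm\e}=\Phi_0+O(1/t)$ uniformly, we obtain
$$C(e^\e t)-2C(t)+C(e^{-\e}t)=O(1/t).$$
By \eqref{slow}, replacing $e^{\pm\e}t$ by $t\pm b$ causes an error $O(t^{-3/2})$.

Take $G=F$. The function $C(t+b)-2C(t)+C(t-b)$ is then bounded and $O(1/|t|)$, so it lies in $L^2(\R)$. It is the Fourier transform of
the spectral measure of $F$ multiplied by $2\cos(b\lambda)-2$. This product is therefore absolutely continuous. As $b$ is arbitrary, the
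spectral measure of $F$ is absolutely continuous away from $\lambda=0$. The functions with this property form a closed subspace, so all of
$L^2(\hat M)$ has it. On $M$, ergodicity excludes an atom at $0$ for functions of mean zero.
\end{proofof}

\section{Generalizations}
A compact translation surface is a flat system. So Section \ref{ae} also applies to a bounded VH-table, where it recovers the ergodicity in
\cite{KMS} and the weak mixing results of \cite{MST1,ACF} for these tables.

The ergodicity in Theorem \ref{almost} holds with the same proof for a random VH-table contained in a horizontal strip, whose law is
invariant and ergodic under horizontal translations. One only has to start the particle at a uniformly distributed height. The horizontal
displacement is then an integrable cocycle of mean zero over an ergodic flow, and such a cocycle is recurrent \cite{At}. Hence the billiard
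in any such random strip is recurrent in almost every direction.

Several questions remain open. Our theorems concern the flow seen from the particle; they do not decide whether the billiard in a single
Poisson table in the plane, with its infinite invariant measure, is recurrent or ergodic. Pockets need overlaps, so for disjoint squares we
obtain only almost every direction. Finally, the dilation argument needs random sizes, and we do not know whether the wind-tree with equal
squares is mixing.

\end{document}
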